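\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\caD}{\mathcal D}
\newcommand{\caR}{\mathcal R}
\newcommand{\caA}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\per}{\operatorname{per}}
\newcommand{\dv}{\operatorname{div}}

\title{A Kosterlitz--Thouless phase for spatial random\\ permutations of the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random permutations $\pi$ of an $N\times N$ box in $\bbZ^2$ with weight
$\exp(-\sum_x(|\pi(x)-x|/W)^p)$, where $p=1$ or $p=2$. Our first result is that for all large $W$, uniformly in $N$, the probability that two points share a cycle lies between two negative powers of their distance, both with exponent of order $W^{-2}$. For small $W$ it decays exponentially, so the model has a transition of Kosterlitz--Thouless type. Our second result is that macroscopic cycles appear at band width $W\asymp\sqrt{\log N}$, as conjectured by Fyodorov and Muirhead, and that above this threshold their lengths follow the Poisson--Dirichlet law. The main tool is a multi-scale scheme that resembles the iterative sampling method of Betz and Taggi. It needs neither correlation inequalities nor reflection positivity.
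\end{abstract}

\section{Introduction}

A spatial random permutation is a permutation of a set of points in which long jumps are penalised. With Gaussian jump weights on a lattice, it goes back to Feynman's work on liquid helium \cite{Fe}. With exponential weights, it was studied by Fyodorov and Muirhead \cite{FM} as a counterpart of random band matrices. In both cases there is a typical jump length $W$, the band width, and the basic question is how far a cycle extends.

Two predictions have been made for the plane. On the basis of simulations, Betz \cite{Be} proposed that the Gaussian model has a Kosterlitz--Thouless transition: for large $W$, the exponential decay of cycles gives way to a power law. Fyodorov and Muirhead \cite[Conjecture 1.16]{FM} conjectured that, in a box of side $N$, macroscopic cycles emerge when $W$ passes $\sqrt{\log N}$. Equivalently, cycles should extend over distances $\exp(\mathrm{const}\cdot W^2)$. The analogous statement for planar band matrices is open; there Lai and Yang \cite{LY} have recently reached the scale $\exp(W^{1-\varepsilon})$.

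The existing rigorous results concern other regimes. Cycles are short when $W$ is small \cite{BU}. In one dimension, Gladkich and Peled \cite{GP} found the scale $W^2$ in the solvable Mallows model, and Drogin and Hern\'andez \cite{DH} proved localisation on scale $W^3$ for models like ours. In dimension three and higher, reflection positivity gives long cycles for nearest neighbour jumps \cite{Ta,QT}, and Klippel, Taggi and Wu \cite{KTW} have extended this approach to more general weights. It rests on an infrared bound, which gives no information for planar jumps of finite variance. In the plane, Taggi and Wu \cite{TW} proved a theorem of Mermin--Wagner type, and Elboim and Peled \cite{EP} analysed the annealed model, in which the points are integrated out. To our knowledge, no power law lower bound was known for planar lattice permutations with such jumps.

In this paper we prove both predictions, for exponential and for Gaussian weights. We show that two points at distance $r$ share a cycle with a probability between $r^{-C/W^2}$ and $r^{-c/W^2}$, up to constant factors. The prefactor in our lower bound is asymptotically optimal, and this allows us to identify the law of the cycle lengths in the whole regime $W^2\gg\log N$.

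The lower bound is the difficult part. Counting the jumps between neighbouring blocks turns a permutation into an integer flow, and hence into an integer height function. One must show that such a function behaves like a real-valued one. The known proofs of statements of this kind do not seem to apply here. The expansion of Fr\"ohlich and Spencer \cite{FS} needs weights with good analytic continuations, whereas our weights vanish outside a finite range, since a block contains finitely many points. The proofs in \cite{La,vEL,AHPS} use correlation inequalities, and our flows live in a random environment with random sources, for which we know of none.

Our method resembles that of Betz and Taggi \cite{BT}, who needed to do without correlation inequalities in the opposite regime of very short cycles. They reveal a permutation in steps, chosen so that the unrevealed part is always a model of the original kind. This Markov property bounds the probability of a bad outcome at each step, whatever happened before, and the bad set dies out like a subcritical branching process. Our scheme acts on the integrality constraints. A first round of sampling removes them everywhere except on a sparse set of \emph{pins}. Each later round looks at isolated groups of pins on a larger scale. It reveals the flow near such a group, apart from one degree of freedom, and tosses a coin. With high probability the group then no longer constrains the rest of the system. In two dimensions this probability does not deteriorate with the scale, so the pins die out. What remains is a real-valued model, to which a spin wave can be applied. An idea from \cite{BT}, that of comparing partition functions by refilling a vacated set, enters the upper bound.

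Several other ingredients have precedents. The degree of freedom that we keep plays the role of the spin waves in \cite{FS}. Removing sparse islands scale by scale is a familiar device, see \cite{DRS}. The final two-sided shift is that of Pfister \cite{Pf}; see \cite{MP} for a version with hard constraints. The upper bound adapts the method of McBryan and Spencer \cite{MS} to permanents.

Section \ref{s:def} contains the definitions and results. In Section \ref{s:part} we compare partition functions and prove the upper bound. In Section \ref{s:flow} we pass from permutations to flows, and in Section \ref{s:iter} we carry out the iterative sampling. The proofs are completed in Section \ref{s:proof}. A geometric lemma is deferred to the Appendix.

\section{Definitions and main results}\label{s:def}

Fix $p\in\{1,2\}$. For $N\in\mathbb N$ and $W>0$, let $\Lambda=\{1,\dots,N\}^2$ and
\[
a(x,y)=\exp\big(-(|x-y|/W)^p\big),
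\]
where $|\cdot|$ is the Euclidean norm. We give a permutation $\pi$ of $\Lambda$ the probability
\[
\bbP(\pi)=\frac1Z\prod_{x\in\Lambda}a(x,\pi(x)).
\]
The partition function $Z$ is the permanent of the matrix $A=(a(x,y))_{x,y\in\Lambda}$. We call the pairs $x\to\pi(x)$ \emph{arcs}, and write $x\leftrightarrow y$ if $x$ and $y$ lie in the same cycle. The letters $c$ and $C$ denote positive absolute constants that may change from line to line. Unless stated otherwise, $o(1)$ tends to zero as $W\to\infty$, uniformly in all other parameters.

\begin{theorem}\label{t:lower}
There is $W_0$ such that for all $N\ge W\ge W_0$ and all distinct $x,y\in\Lambda$,
\[
\bbP(x\leftrightarrow y)\ \ge\ \big(\tfrac12-o(1)\big)\Big(2+\frac{|x-y|}{W}\Big)^{-C/W^2}.
\]
\end{theorem}

\begin{theorem}\label{t:upper}
For all $N\ge W\ge1$ and all $x,y\in\Lambda$,
\[
\bbP(x\leftrightarrow y)\ \le\ C\Big(1+\frac{|x-y|}{W}\Big)^{-c/W^2}.
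\]
\end{theorem}

Small values of $W$ behave differently. The probability of a given cycle is at most the product of its weights, and a cycle through $x$ and $y$ has Euclidean length at least $2|x-y|$. Summing over cycles gives $\bbP(x\leftrightarrow y)\le\exp(-|x-y|/W^p)$ as soon as $\sum_{z\in\bbZ^2\setminus\{0\}}a(0,z)^{1/2}\le\frac12$. In that regime the expected length of a cycle is bounded. For fixed large $W$, Theorem \ref{t:lower} shows that it is at least $cN^{2-C/W^2}$.

Let $\lambda_1\ge\lambda_2\ge\dots$ be the cycle lengths of $\pi$ divided by $N^2$. Recall that for a uniform permutation, the normalised cycle lengths converge to the Poisson--Dirichlet law $\mathrm{PD}(1)$.

\begin{theorem}\label{t:band}
Let $N\to\infty$ and $W=W(N)\in[1,N]$.
\begin{itemize}
\item[(i)] If $W^2/\log N\to0$, then $\lambda_1\to0$ in probability.
\item[(ii)] If $\liminf W^2/\log N>0$, then $\liminf\bbE\lambda_1>0$.
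\item[(iii)] If $W^2/\log N\to\infty$, then $(\lambda_1,\lambda_2,\dots)$ converges in law to $\mathrm{PD}(1)$.
\end{itemize}
\end{theorem}

From now on $N\ge W\ge1$. Put $L=\lfloor N/W\rfloor$ and divide $\{1,\dots,N\}$ into $L$ intervals with lengths in $[W/2,3W]$. Their products are the \emph{blocks} $B_u$. They are indexed by the vertices $u$ of the grid graph $\Gamma=\{1,\dots,L\}^2$.

\section{Open paths and partition functions}\label{s:part}

We write $A[\Omega,\Omega']$ for the submatrix with rows $\Omega$ and columns $\Omega'$, and $Z(\Omega)=\per A[\Omega,\Omega]$. For distinct $x,y$, let $Z_+$ be the permanent of the matrix obtained from $A$ by replacing row $y$ with a second copy of row $x$, and column $x$ with a second copy of column $y$. The following identity comes from reversing a path, as in \cite{QT}.

\begin{proposition}\label{p:open}
We have $\bbP(x\leftrightarrow y)=Z_+/(2Z)$.
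\end{proposition}

\begin{proof}
A term of $Z_+$ consists of cycles and of two disjoint paths, which lead from the two copies of $x$ to the two copies of $y$. Reverse the path that starts at the second copy of $x$, and identify the copies. Since $a$ is symmetric, the result is a permutation of the same weight, in which $x\leftrightarrow y$. Each such permutation arises exactly twice.
\end{proof}

The Cauchy--Schwarz inequality in a symmetric tensor power gives the following bound \cite{MN}. If $\left(\begin{smallmatrix}A'&M\\M^T&A'\end{smallmatrix}\right)$ is positive semidefinite and $|\Omega|=|\Omega'|$, then
\begin{equation}\label{e:cs}
(\per M[\Omega,\Omega'])^2\le\per A'[\Omega,\Omega]\,\per A'[\Omega',\Omega'].
\end{equation}
The Fourier transform of $e^{-|x|^p}$ on $\mathbb R^2$ is $\hat a(k)=2\pi(1+|k|^2)^{-3/2}$ for $p=1$, and $\hat a(k)=\pi e^{-|k|^2/4}$ for $p=2$. Both are positive, so \eqref{e:cs} applies with $A'=M=A$.

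The next estimate is our version of the refilling bound \cite[Proposition 3.1]{BT}.

\begin{proposition}\label{p:refill}
For all $S\subset\Lambda$ we have $Z(\Lambda\setminus S)\le(C/W^2)^{|S|}Z$. Moreover, for distinct $z_1,\dots,z_j$ and arbitrary $w_1,\dots,w_j$,
\begin{equation}\label{e:arcs}
\bbP\big(\pi(z_i)=w_i\text{ for all }i\big)\le\prod_{i=1}^j\frac{C\,a(z_i,w_i)}{W^2}.
\end{equation}
\end{proposition}

\begin{proof}
For $\Omega\subset\Lambda$, let $j(z)$ be the number of points of $\Omega$ in the block of $z$. Let $m$ be the smallest constant such that $Z(\Omega\setminus z)/Z(\Omega)\le mW^2/j(z)^2$ for all $\Omega$ and all $z\in\Omega$. We claim that $m\le C$.

Put $G(z,w)=\per A[\Omega\setminus z,\Omega\setminus w]/Z(\Omega)$. By \eqref{e:cs}, $G(z,w)\le mW^2/(j(z)j(w))$. Summing block by block, we get $\sum_wa(z,w)^{1/2}G(z,w)\le CmW^2/j(z)$. Since $\sum_wa(z,w)G(z,w)=1$, H\"older's inequality yields
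\[
\sum_wa(z,w)^{5/4}G(z,w)\ge c\,\big(mW^2/j(z)\big)^{-1/2}.
\]
Let $x\notin\Omega$ and $j=j(x)$. For $z$ in the block of $x$ we have $a(z,x)\ge c$ and $a(x,w)\ge c\,a(z,w)^{5/4}$. Hence
\[
\frac{Z(\Omega\cup x)}{Z(\Omega)}=1+\sum_{z,w\in\Omega}a(z,x)a(x,w)G(z,w)\ge1+\frac{c\,j^{3/2}}{m^{1/2}W}.
\]
As $j\le9W^2$, this implies $m\le\max(1,Cm^{1/2})$, which proves the claim.

Now remove the points of $S$ one at a time. Removing $k$ points from a block with $n\ge W^2/4$ points gives a factor of at most $(CW^2)^k((n-k)!/n!)^2$. The first assertion follows because $n!/(n-k)!\ge(n/e)^k$. Together with \eqref{e:cs}, it implies \eqref{e:arcs}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t:upper}}]
We may assume that $\ell=|x-y|\ge W$. For a small $t>0$ define
\[
h(z)=\frac t2\log\frac{\ell^2+|z-x|^2}{W^2+|z-x|^2},\qquad M(z,z')=a(z,z')\,e^{h(z)-h(z')}.
\]
Then $h(x)-h(y)\ge t\log(\ell/W)-t$. Put
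\[
\varrho(z)=W+|z-x|,\qquad\nu=\frac W\varrho\min\Big(1,\frac\ell\varrho\Big),\qquad\epsilon=t^2\nu^2+t\Big(\frac W\varrho\Big)^3 .
\]
For multi-indices $i$ of order one or two, the functions $\mu_i=W^{|i|}\partial^ih/i!$ are bounded by $Ct\nu$. The third derivatives of $h$ are bounded by $Ct\varrho^{-3}$.

We first show that, with $A'=A+CW^2\operatorname{diag}(\epsilon)$,
\begin{equation}\label{e:psd}
2\langle f,Mg\rangle\le\langle f,A'f\rangle+\langle g,A'g\rangle\qquad\text{for all }f,g\in\mathbb R^\Lambda .
\end{equation}
Write $\zeta=(z'-z)/W$, and let $A_i(z,z')=\zeta^ia(z,z')$ and $D=-\sum_i\operatorname{diag}(\mu_i)A_i$. The ratio $\epsilon(z)/\epsilon(z')$ is bounded by a polynomial in $|\zeta|$. So Taylor's theorem and the antisymmetry of $h(z)-h(z')$ give
\[
|(M-A-D)(z,z')|+|(D+D^T)(z,z')|\le Ce^{-|\zeta|/2}\min(\epsilon(z),\epsilon(z')).
\]
The bilinear forms of these two matrices are therefore bounded by $CW^2(\langle f,\epsilon f\rangle+\langle g,\epsilon g\rangle)$, and we obtain
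\[
2\langle f,Mg\rangle\le\langle f,Af\rangle+\langle g,Ag\rangle-\langle g-f,A(g-f)\rangle+2\langle f,D(g-f)\rangle+CW^2\big(\langle f,\epsilon f\rangle+\langle g,\epsilon g\rangle\big).
\]
By Poisson summation, the symbol of $A$ on $\bbZ^2$ is $W^2\sum_{n\in\bbZ^2}\hat a(W(k+2\pi n))$. Up to a phase, the symbol of $A_i$ is the same sum with $\partial^i\hat a$ in place of $\hat a$. For both values of $p$ we have $|\partial^i\hat a(k)|^2\le C(1+|k|)^{-3}\hat a(k)$. The Cauchy--Schwarz inequality thus gives $\|A_i(g-f)\|^2\le CW^2\langle g-f,A(g-f)\rangle$. Consequently
\[
2\langle f,D(g-f)\rangle\le\langle g-f,A(g-f)\rangle+CW^2\langle f,t^2\nu^2f\rangle,
\]
and \eqref{e:psd} follows.

Expanding in the diagonal part of $A'$ and using Proposition \ref{p:refill}, we find
\[
\per A'[\Lambda\setminus S,\Lambda\setminus S]\le(C/W^2)^{|S|}Ze^{CE},\qquad E=\sum_z\epsilon(z)\le Ct^2W^2\big(1+\log(\ell/W)\big)+CtW^2 .
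\]
By \eqref{e:psd} and \eqref{e:cs}, for $|S|=|T|$,
\begin{equation}\label{e:minor}
\per A[\Lambda\setminus S,\Lambda\setminus T]=e^{\sum_Sh-\sum_Th}\per M[\Lambda\setminus S,\Lambda\setminus T]\le e^{\sum_Sh-\sum_Th}(C/W^2)^{|S|}Ze^{CE}.
\end{equation}
We now expand $Z_+$ along the additional row and column:
\[
Z_+=a(x,y)\per A[\Lambda\setminus y,\Lambda\setminus x]+\sum_{z\ne y,\,w\ne x}a(x,w)a(z,y)\per A[\Lambda\setminus\{y,z\},\Lambda\setminus\{x,w\}].
\]
Since $|\nabla h|\le Ct/W$, inserting \eqref{e:minor} gives $Z_+\le CZe^{h(y)-h(x)+CE}$. We choose $t=c/W^2$ with $c$ small and apply Proposition \ref{p:open}.
\end{proof}

\section{The Markov property and integer flows}\label{s:flow}

In this section and the next, $W$ is large. We first make a few points interchangeable. Put $k=\lceil\log W\rceil$, and let $Q,Q'\subset\Lambda$ be disjoint sets with at most $k$ points each and diameter at most $Ck$. Let $[z]$ be $Q$ if $z\in Q$, $Q'$ if $z\in Q'$, and $\{z\}$ otherwise. Define
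\[
\tilde a(z,w)=\min\{a(z',w'):z'\in[z],\,w'\in[w]\}.
\]
A tilde marks objects defined with these weights.

\begin{lemma}\label{l:tilde}
We have $\tilde Z\ge(1-o(1))Z$, and hence $\tilde\bbP\le(1+o(1))\bbP$.
\end{lemma}

\begin{proof}
Only arcs with an end in $Q\cup Q'$ change their weight, and for these $0\le1-\tilde a/a\le CkW^{-1}(1+|z-w|/W)$. By \eqref{e:arcs}, $\tilde Z/Z=\bbE\prod_z(\tilde a/a)(z,\pi(z))\ge1-Ck^2/W$.
\end{proof}

Fix distinct points $x\in B_u$ and $y\in B_v$. Choose $Q$ and $Q'$ as above, with exactly $k$ points each, such that $x\in Q\subset B_u$ and $y\in Q'\subset B_v$. For the rest of this section we work under $\tilde\bbP$.

A \emph{type} $\tau$ is a vertex or an edge of $\Gamma$, regarded as a set of one or two vertices. Let
\[
b_\tau(w)=\tfrac15\min\{\tilde a(z,w):z\in B_{u'},\ u'\in\tau\}.
\]
Given $\pi$, we treat the arcs independently. An arc $z\to w$ with $z\in B_{u'}$ receives each of the at most five types $\tau\ni u'$ with probability $b_\tau(w)/\tilde a(z,w)$, and otherwise stays untyped. We keep the untyped arcs, and the end point and type of every typed arc, but we discard which typed arc starts where. Let $\caD$ be what we have kept. It determines the number $K_\tau$ of arcs of type $\tau$, and the number $r_{u'}$ of typed arcs that start in $B_{u'}$.

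Orient the edges of $\Gamma$, and let $n_e$ be the number of arcs of type $e$ that start in the block at the tail of $e$. We call a function on the oriented edges a \emph{flow}, and write $\dv$ for outflow minus inflow. Counting the typed arcs that start in each block shows that $\dv n=q$, where
\[
q(u')=r_{u'}-K_{\{u'\}}-\sum_{e\text{ with head }u'}K_e .
\]
The weight of a typed arc does not depend on its starting point. Given $\caD$, the number of ways to restore the starting points is
\begin{equation}\label{e:Y}
Y(q)\prod_{u'}r_{u'}!\,,\qquad\text{where}\quad Y(q)=\sum_{n:\,\dv n=q}\ \prod_e\binom{K_e}{n_e}.
\end{equation}
This gives the Markov property that we need: \emph{conditionally on $\caD$, the flow $n$ has probability proportional to $\prod_e\binom{K_e}{n_e}$ on $\{\dv n=q\}$.}

Call an edge $e$ \emph{thin} if $\min(n_e,K_e-n_e)<c_0W^2$.

\begin{lemma}\label{l:thin}
If the constant $c_0>0$ is small enough, then any $j$ vertex-disjoint edges are all thin with probability at most $W^{-j}$.
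\end{lemma}

\begin{proof}
Call an arc \emph{short} if its length is at most $\kappa W$. Call a block \emph{long} if fewer than half of the arcs starting in it are short. By \eqref{e:arcs} and a union bound over the starting points of the long arcs, for a large constant $\kappa$ any $j$ given blocks are all long with probability at most $2e^{-cW^2j}$.

A short arc receives each available type with probability at least $c(\kappa)>0$. Suppose that neither block of $e$ is long. Given $\pi$, both $n_e$ and $K_e-n_e$ then dominate binomial variables with mean $cW^2$. So $e$ is thin with conditional probability at most $e^{-cW^2}$, independently for disjoint edges. Among $j$ thin edges, at least half are thin for the same one of these two reasons. This gives the bound $C^je^{-cW^2j}$.
\end{proof}

Put $\mathbf e=2(\one_u-\one_v)$ and
\[
\caR=\frac{\sqrt{Y(q+\mathbf e)\,Y(q-\mathbf e)}}{Y(q)} .
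\]

\begin{proposition}\label{p:reduce}
There is a function $\Theta\in[0,1]$ of $\caD$ such that $\tilde\bbE\Theta\ge1-o(1)$ and
\[
\bbP(x\leftrightarrow y)\ge\big(\tfrac12-o(1)\big)\,\tilde\bbE(\Theta\caR).
\]
\end{proposition}

\begin{proof}
In the matrix $\tilde A$, the rows in $Q$ are identical, and so are the rows in $Q'$, the columns in $Q$ and the columns in $Q'$. Let $\tilde Z(m)$ be the permanent when these four groups have sizes $m=(m_1,\dots,m_4)$. With $m^0=(k,k,k,k)$ and $\delta=(1,-1,-1,1)$, we have $\tilde Z(m^0)=\tilde Z$ and $\tilde Z(m^0+\delta)\le Z_+$. Transposition shows that $\tilde Z(m^0+\delta)=\tilde Z(m^0-\delta)$.

The decomposition according to $\caD$ is available for every $m$. Let $s_1$ and $s_2$ count the typed arcs starting in $Q$ and in $Q'$. Let $s_3$ count the arcs of type $\{u\}$ ending in $Q$, and $s_4$ the arcs of type $\{v\}$ ending in $Q'$. Choosing the corresponding rows and columns gives the factor $\prod_i\binom{m_i}{s_i}\,b^{s_3}b'^{\,s_4}$, where $b=b_{\{u\}}(x)$ and $b'=b_{\{v\}}(y)$. Apart from this factor and \eqref{e:Y}, everything depends on $m$ and $s$ only through $m-s$.

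Replace $(m^0,s)$ by $(m^0+\delta,s+\delta)$ and leave all other choices unchanged. Then $q$ becomes $q+\mathbf e$, and the weight is multiplied by
\[
\Big(\frac{k+1}k\Big)^2\,\frac{s_2s_3}{(s_1+1)(s_4+1)}\ \frac{b'}{b}\ \frac{r_u+1}{r_v}\ \frac{Y(q+\mathbf e)}{Y(q)} .
\]
The factor with $r_u$ and $r_v$ is absent if $u=v$. For $-\delta$ the roles of $x$ and $y$ are exchanged. If all $s_i$ are positive, the geometric mean of the two multipliers is at least $\Theta\caR$, where
\[
\Theta=\prod_{i=1}^4\Big(\frac{s_i}{s_i+1}\Big)^{1/2}.
\]
Averaging over the two signs gives $Z_+\ge\tilde Z\,\tilde\bbE(\Theta\caR)$. By Proposition \ref{p:open} and Lemma \ref{l:tilde}, it remains to show that each $s_i$ tends to infinity in probability.

Consider the event that at least half of the arcs are short in each of three families: those starting in $Q$, those ending in $Q$, and those starting in $B_u$. By \eqref{e:arcs} and Markov's inequality, its probability is as close to one as we wish if $\kappa$ is large. On this event $s_1$ dominates a binomial variable with mean $c(\kappa)k$.

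For $s_3$, let $I$ be the number of arcs from $B_u$ to $Q$, and suppose that the event occurs with $I=i<k/4$. Then there are at least $k/4$ short arcs $z\to w_0$ with $z\notin B_u$ and $w_0\in Q$. There are also at least $cW^2$ short arcs $z'\to w$ with $z'\in B_u$ and $w\notin Q$. Replacing such a pair by $z'\to w_0$ and $z\to w$ increases $I$ by one and multiplies the weight by at least $c(\kappa)$. Each resulting permutation arises in at most $(i+1)C(\kappa)W^2$ ways. So the event and $\{I=i\}$ occur together with probability at most $C(\kappa)(i+1)/k$. Hence $I\to\infty$ in probability. Each of these $I$ arcs has type $\{u\}$ with probability at least $c$, so $s_3\to\infty$ as well. The same arguments apply to $s_2$ and $s_4$.
\end{proof}

\section{Iterative sampling}\label{s:iter}

This section is devoted to the following estimate. Its proof uses only the conditional law of $n$ and Lemma \ref{l:thin}, and we drop the tildes. Distances in $\Gamma$ are taken in the supremum norm.

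\begin{theorem}\label{t:flow}
Let $\ell$ be the distance between $u$ and $v$. For every function $\Theta\in[0,1]$ of $\caD$ with $\bbE\Theta\ge\frac12$,
\[
\bbE(\Theta\caR)\ge(\bbE\Theta-o(1))\,(2+\ell)^{-C/W^2}.
\]
\end{theorem}

We regard $\Gamma$ as a subgraph of $\bbZ^2$, whose faces are then \emph{inner} or \emph{exterior}. All functions $\psi$ on faces are required to vanish on the exterior ones. Let $\nabla_e\psi$ be the value to the left of $e$ minus the value to its right. The flows without divergence are exactly the gradients, and integer flows come from integer functions. Let $\Delta(z,r)$ be the square of faces within distance $r$ of $z$. An edge \emph{lies in} a square if both of its faces do.

We begin with the class of models that our sampling steps will preserve.

\begin{definition}
A \emph{state} $\sigma$ consists of a set $F$ of \emph{frozen} edges, a set $P$ of inner faces called \emph{pins}, a real flow $\eta^\circ$, and compactly supported weights $w_e\ge0$ for $e\notin F$. Let
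\[
H(F,P)=\{\psi:\ \nabla\psi=0\text{ on }F,\ \ \psi\in\bbZ\text{ on }P\},
\]
a closed subgroup of a real vector space, with Haar measure $\dd\psi$. The \emph{law of $\sigma$} is that of the flow $\eta=\eta^\circ+\nabla\psi$ on the edges outside $F$, where $\psi\in H(F,P)$ has density proportional to $\prod_{e\notin F}w_e(\eta_e)$.
\end{definition}

If there is an integer flow $J$ that has divergence $\mathbf e$ and vanishes on $F$, we put
\[
Z^\epsilon_\sigma=\int_{H(F,P)}\prod_{e\notin F}w_e(\eta^\circ_e+\epsilon J_e+\nabla_e\psi)\,\dd\psi,\qquad\epsilon\in\{0,+,-\}.
\]
This does not depend on the choice of $J$. If there is no such flow, we define $Z^0_\sigma$ by the same formula and put $Z^\pm_\sigma=0$. Finally, let $\caR(\sigma)=\sqrt{Z^+_\sigma Z^-_\sigma}/Z_\sigma^0$.

A sampling step will reveal some information and replace $\sigma$ by a random state $\sigma'$. We call the step \emph{admissible} if it comes from a decomposition
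\begin{equation}\label{e:adm}
Z^0_\sigma=\int Z^0_{\sigma'}\,\mu(\dd\sigma'),\qquad Z^\pm_\sigma\ge\int Z^\pm_{\sigma'}\,\mu(\dd\sigma'),
\end{equation}
with one positive measure $\mu$, where the first identity is the disintegration of the law of $\sigma$ according to the revealed information. Such a step has two properties. First, given everything revealed so far, the flow on the unfrozen edges has the law of $\sigma'$. Second, by the Cauchy--Schwarz inequality,
\begin{equation}\label{e:super}
\caR(\sigma)\ge\bbE\big(\caR(\sigma')\,\big|\,\sigma\big).
\end{equation}
The simplest admissible step is to \emph{freeze} a set $F'$ of edges, by revealing $\eta$ on it. Here \eqref{e:adm} is integration along the cosets of $H(F\cup F',P)$, with a flow $J$ that vanishes on $F\cup F'$ if one exists.

Our first step turns the integer flow into a real one. Let $\chi$ be the probability density proportional to $\exp(-1/(1-t^2))$ on $(-1,1)$. Independently of each other and of $(\caD,n)$, take variables $U_z$ uniform on $[0,1)$ for the inner faces, and $X_e$ with density $\chi$ for the edges. Put
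\[
\eta=n+\nabla U,\qquad\bar\eta_e=\eta_e-WX_e,\qquad D_e=(1-|X_e|)^{-1}.
\]
The $D_e$ are independent and identically distributed, and all their moments are finite.

\begin{proposition}\label{p:first}
There is a random state $\sigma_0$, with pins $P_0$ and frozen edges $F_0$, such that:
\begin{itemize}
\item[(i)] Given $\caD$ and $\sigma_0$, the flow $\eta$ has the law of $\sigma_0$, and $\caR\ge\bbE(\caR(\sigma_0)\mid\caD)$.
\item[(ii)] Every inner face adjacent to an edge of $F_0$ is a pin.
\item[(iii)] For $e\notin F_0$ and $|t-\eta_e|\le W/(2D_e)$, we have $w_e(t)>0$ and $|(\log w_e)''(t)|\le CW^{-2}D_e^3$.
\item[(iv)] Any $j$ faces at mutual distances greater than $10$ are all pins with probability at most $W^{-j/10}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\beta_e(t)=\binom{K_e}t$, defined for real $t\in[0,K_e]$ by the Gamma function. Given $\caD$, the triple $(n,U,\bar\eta)$ has density proportional to $\prod_e\beta_e(n_e)\chi((\eta_e-\bar\eta_e)/W)$. If we write $n=n^\circ+\nabla h$, then $\eta=n^\circ+\nabla(h+U)$. Summation over $n$ and integration over $U$ together amount to Lebesgue integration over the real function $h+U$. Fixing $U_z$ fixes this function modulo one at $z$.

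Call $e$ \emph{regular} if $c_0W^2/2\le\bar\eta_e\le K_e-c_0W^2/2$. An edge that is not thin is regular. For regular $e$ we have $|(\log\beta_e)''|\le CW^{-2}$ within distance $3W$ of $\bar\eta_e$, and we put
\[
w_e(t)=\beta_e(t)\,\chi\big((t-\bar\eta_e)/W\big),\qquad\theta_e=(\log\beta_e)'(\bar\eta_e).
\]
These weights satisfy (iii). Moreover
\[
\beta_e(n_e)=\beta_e(\eta_e)\,e^{-\theta_e\nabla_eU}f_e,\qquad|f_e-1|\le C_1/W,
\]
where $f_e$ depends only on $n_e$, $\nabla_eU$, $\bar\eta_e$ and $K_e$. Set $\theta_e=0$ on the other edges. Summation by parts gives $\sum_e\theta_e\nabla_eU=\sum_z\Xi_zU_z$, where $\Xi_z$ is the signed sum of $\theta$ around $z$.

We now split each small factor into a constant and a nonnegative remainder. For regular edges the constant part of $f_e$ is $1-C_1/W$. For faces with $|\Xi_z|\le W^{-1/2}$, the constant part of $e^{-\Xi_zU_z}$ is $\exp(-W^{-1/2})$. Independent coins select one of the two parts of each factor, with probabilities proportional to their sizes. Let $F_0$ consist of the edges that are irregular or select the remainder. Let $P_0$ consist of the inner faces that are adjacent to $F_0$, have $|\Xi_z|>W^{-1/2}$, or select the remainder.

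We reveal $\bar\eta$, the coins, $U$ on $P_0$, and $n$ on $F_0$. All factors of the density are then fixed, except for $\prod_{e\notin F_0}w_e(\eta_e)$. This defines $\sigma_0$. The same splitting applies to $Y(q\pm\mathbf e)$, and adding $\pm J$ to $n$ changes none of the fixed factors if $J$ vanishes on $F_0$. So \eqref{e:adm} holds with $Y(q)$ and $Y(q\pm\mathbf e)$ on the left, and (i) follows.

For (iv), a pin $z$ has one of three causes. The first is a thin edge adjacent to $z$, and Lemma \ref{l:thin} covers this. The second is a coin at $z$ or at an adjacent edge. Each coin selects the remainder with conditional probability at most $CW^{-1/2}$, independently of the others. The third is that no adjacent edge is thin and $|\Xi_z|>W^{-1/2}$. In that case the derivative of $\sum_e\log\beta_e(n_e+\xi\nabla_e\one_z)$ at $\xi=0$ equals $\Xi_z+O(1/W)$. Changing $h_z$ by $\pm\lfloor W\rfloor$, with the right sign, therefore multiplies the weight of $n$ by at least $\exp(W^{1/2}/3)$. This map is at most two-to-one. So $j$ separated faces all have the third cause with probability at most $2^j\exp(-jW^{1/2}/3)$.

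Among $j$ pins, at least $j/3$ share a cause. The probability in (iv) is thus at most $C^jW^{-j/6}\le W^{-j/10}$.
\end{proof}

The weights $w_e$ and the values of $\eta$ on unfrozen edges never change in what follows. We come to the step that removes pins.

\begin{proposition}[\textbf{Releasing pins}]\label{p:release}
Let $\sigma$ be a state, $z\in P$, and let $\Delta=\Delta(z,4r)$ consist of inner faces. Put $I=P\cap\Delta$. Let $\varphi$ be a function with $\nabla\varphi=0$ on $F$, $\varphi=1$ on $I$, and $\varphi=0$ outside $\Delta(z,4r-1)$. Then there is an admissible step, called an \emph{attempt}, that freezes the edges in $\Delta$ and either \emph{succeeds}, in which case $I$ is deleted from $P$, or \emph{fails}, in which case $P$ is unchanged.

Call the attempt \emph{calm} if the function $t\mapsto\sum_e\log w_e(\eta_e+t\nabla_e\varphi)$, summed over the unfrozen edges in $\Delta$, is finite on $|t|\le W^{1/2}$ and has second derivative at most $1/W$ in absolute value there. Given $\sigma$, the attempt is calm and fails with probability at most $2W^{-1/4}$.
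\end{proposition}

\begin{proof}
Let $F'$ be the union of $F$ and the edges in $\Delta$. Reveal $\eta$ on the unfrozen edges in $\Delta$, up to multiples of $\nabla\varphi$. Let $\eta^1\in\eta^\circ+\nabla H(F,P)$ be a flow compatible with this information, chosen as a function of it. The remaining freedom is
\[
\eta=\eta^1+\nabla\psi+\xi\nabla\varphi,\qquad\psi\in H(F',P\setminus I),\quad\xi\in\bbZ-\psi(z).
\]
Indeed, $\psi$ is constant on $\Delta$, and so the constraints at all pins in $I$ reduce to the single condition on $\xi$. The weight of this configuration is
\[
g(\xi)\prod_{e\notin F'}w_e(\eta^1_e+\nabla_e\psi),\qquad\text{where}\quad g(\xi)=\prod_{e\in F'\setminus F}w_e(\eta^1_e+\xi\nabla_e\varphi).
\]
Define
\[
g_*(\xi)=\int_{\xi-1}^{\xi}\min_{[t,t+1]}g\ \dd t .
\]
Then $\min_{[\xi-1,\xi+1]}g\le g_*(\xi)\le g(\xi)$. The crucial property of $g_*$ is that its sum over a coset of $\bbZ$ is the same for all cosets.

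We declare success with probability $g_*(\xi)/g(\xi)$. In that case the sum over $\xi$ gives a constant that does not depend on $\psi(z)$. We are left with the state given by $F'$, $P\setminus I$ and $\eta^1$. In case of failure we reveal $\eta$ on the edges in $\Delta$, which leaves a state with frozen edges $F'$ and pins $P$. If some integer flow $J$ with divergence $\mathbf e$ vanishes on $F'$, then replacing $\eta^1$ by $\eta^1\pm J$ affects neither $g$ nor the condition on $\xi$. If there is none, the new $Z^\pm$ are zero. In both cases \eqref{e:adm} holds.

For the probability bound, condition also on $\psi$, so that $\xi$ has probability proportional to $g$ on a coset of $\bbZ$. At a calm point $\xi$ with $|(\log g)'(\xi)|\le W^{-1/4}$, the chance of failure is at most $W^{-1/4}+W^{-1}$. At any other calm point, moving $\xi$ by $\pm\lfloor W^{1/2}\rfloor$ multiplies $g$ by at least $\exp(W^{1/4}/2)$. Those points therefore have total probability at most $2\exp(-W^{1/4}/2)$.
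\end{proof}

We apply this step along the scales
\[
R_0=W^{1/200},\qquad R_{k+1}=R_k^{6/5},\qquad\rho_k=R_k^{11/10}.
\]
Let $k_*$ be the first $k\ge0$ with $\rho_k\ge L/20$.

\begin{definition}[\textbf{Sampling strategy}]
For $0\le k<k_*$, let $P_k$ be the set of pins at the beginning of stage $k$. A pin $z\in P_k$ is \emph{isolated} if no point of $P_k$ has distance in $(R_k,R_{k+1}/3]$ from it. In that case $P_k\cap\Delta(z,R_k)$ is an \emph{island}. In each island we choose one isolated pin $z$ by a fixed rule. We call it a \emph{centre of level $k$}, and call $\Delta(z,\rho_k)$ its \emph{zone}. The islands are treated one after another.
\begin{itemize}
\item If the zone contains an exterior face, we freeze its edges and delete the island from the set of pins.
\item Otherwise we make attempts at $z$ with $r=R_k,4R_k,16R_k,\dots$, until one succeeds or $4r$ would exceed $\rho_k$.
\end{itemize}
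The pins that remain form $P_{k+1}$.
\end{definition}

Two isolated pins either define the same island or are more than $R_{k+1}/3$ apart. Zones of the same level are therefore far from each other. The first alternative is admissible, because after freezing every $\psi$ vanishes on the zone, so that the pins there impose no constraint. Adjacent pins are deleted together. By Proposition \ref{p:first}(ii), at all times each frozen edge either lies in a zone or has only pins as inner faces.

We still have to specify $\varphi$ for an attempt at stage $k$. Start from a function $\varphi^0$ that equals one on $\Delta(z,2r)$, vanishes outside $\Delta(z,3r)$, and has $|\nabla\varphi^0|\le2/r$. Apply Lemma \ref{l:flat} to $\nabla\varphi^0$ and the centres of levels below $k$, and add the resulting function to $\varphi^0$. Since $10\rho_{k-1}\le r/2$, the sum $\varphi$ equals one on $\Delta(z,r)$ and vanishes outside $\Delta(z,4r-1)$. Its gradient vanishes on the zones of lower levels. All other frozen edges in $\Delta(z,4r)$ lie in $\Delta(z,r+1)$, where $\varphi=1$ as well. So $\varphi$ is as required in Proposition \ref{p:release}.

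In the notation of Lemma \ref{l:flat}, $|\nabla_e\varphi|\le C^{\nu(e)+1}/r$. For $j<k$ we have $r\ge R_{j+1}$, and so the proportion of edges in $\Delta(z,4r)$ with $\nu(e)=j+1$ is at most $C(\rho_j/R_{j+1})^2=CR_j^{-1/5}$. The scales grow doubly exponentially, whence
\begin{equation}\label{e:bump}
\max_e|\nabla_e\varphi|\le r^{-1/2},\qquad\sum_e|\nabla_e\varphi|^4\le Cr^{-2}.
\end{equation}
The second bound, which is scale invariant, is special to two dimensions.

\begin{proposition}[\textbf{Extinction of the pins}]\label{p:die}
For $0\le k\le k_*$, any $j$ faces at mutual distances greater than $R_k$ all belong to $P_k$ with probability at most $R_k^{-20j}$.
\end{proposition}

\begin{proof}
For $k=0$ this is Proposition \ref{p:first}(iv). Assume the claim for some $k<k_*$.

Call a face $z$ \emph{rough} if the sum of $D_e^6$ over the edges in $\Delta(z,5r)$ exceeds $Wr^2$ for one of the radii $r$ used at stage $k$. For a given $r$, this sum has mean at most $Cr^2$, and its centred moment of even order $m$ is at most $C(m)r^m$. Hence $z$ is rough with probability at most $R_k^{-300}$. These events are independent for faces that are more than $R_{k+1}$ apart.

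If an island contains a face that is not rough, all attempts at this island are calm. Indeed, $D_e\le(Wr^2)^{1/6}$ on $\Delta(z,4r)$, where $z$ is the centre. By \eqref{e:bump} we get $W^{1/2}|\nabla_e\varphi|\le W/(2D_e)$, so Proposition \ref{p:first}(iii) applies. The second derivative is then at most
\[
CW^{-2}\sum_eD_e^3|\nabla_e\varphi|^2\le CW^{-2}(Wr^2)^{1/2}r^{-1}\le1/W .
\]

Let $z_1,\dots,z_j$ be more than $R_{k+1}$ apart. If $z_i\in P_{k+1}$, then $z_i\in P_k$ and one of the following holds:
\begin{itemize}
\item[(a)] some $z_i'\in P_k$ has distance in $(R_k,R_{k+1}/3]$ from $z_i$;
\item[(b)] $z_i$ is isolated, and all attempts at its island are calm and fail;
\item[(c)] $z_i$ is rough.
\end{itemize}
Prescribe one case for each $i$, with $j_a$, $j_b$ and $j_c$ indices in the three cases. The islands in case (b) are distinct, and each of them undergoes at least $c\log R_k$ attempts. Whether a failed attempt was calm is known once it has been made. We may therefore apply Proposition \ref{p:release} to one attempt after another. Given the history before stage $k$, the events (b) have joint probability at most $(2W^{-1/4})^{cj_b\log R_k}\le R_k^{-20j_b}$.

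There are at most $R_{k+1}^2$ choices for each $z_i'$, and the points $z_i$ and $z_i'$ are more than $R_k$ apart from each other. By the induction hypothesis, the indices in cases (a) and (b) behave as prescribed with probability at most $(R_{k+1}^2R_k^{-40})^{j_a}R_k^{-40j_b}$. The indices in case (c) do so with probability at most $R_k^{-300j_c}$. We combine these bounds by $\bbP(E\cap E')\le\bbP(E)^{9/10}\bbP(E')^{1/10}$ and sum over the prescriptions. The result is at most
\[
\big(R_k^{-33}+R_k^{-36}+R_k^{-30}\big)^j\le R_k^{-24j}=R_{k+1}^{-20j}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t:flow}}]
Let $\sigma$ be the state after the last stage. Let $\caA_1$ be the event that $P_{k_*}=\emptyset$ and that, for each $k$, no centre of level $k$ lies within distance $30\rho_k$ of $u$ or $v$. Since $L\le20\rho_{k_*}$, Proposition \ref{p:die} gives
\[
\bbP(\caA_1^c)\le C\sum_{k\ge0}\rho_k^2R_k^{-20}=o(1).
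\]

Let $d(e)$ be the distance from $e$ to $\{u,v\}$, and put $\bar\omega_e=\one\{d(e)\le C\ell\}/(1+d(e))$. There is a real flow $\omega^0$ with divergence $\mathbf e$ and $|\omega^0_e|\le C\bar\omega_e$. To construct it, take a square of $(\ell+1)^2$ vertices in $\Gamma$ that contains $u$ and $v$. Spread a unit mass from $u$ uniformly over this square, passing through nested squares whose sides double. A step of size $s$ can be made with a flow bounded by $C/s$. Subtract the corresponding flow from $v$, and multiply by two.

On $\caA_1$ we apply Lemma \ref{l:flat} to $\omega^0$ and all centres. As no pins are left, every frozen edge lies in a zone. We obtain a flow $\omega$ with divergence $\mathbf e$ that vanishes on the frozen edges. If $\nu(e)=k+1$, then $d(e)\ge19\rho_k$. So, after increasing the constant in the definition of $\bar\omega$,
\[
|\omega_e|\le C^{\nu(e)+1}\bar\omega_e .
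\]
By Proposition \ref{p:die}, $\bbP(\nu(e)=k+1)\le C\rho_k^2R_k^{-20}$. Hence $C^{\nu(e)}$ has bounded eighth moment.

Write $\omega=J^0+\nabla\psi$ with an integer flow $J^0$. Across a frozen edge $\psi$ changes by an integer. Therefore the integer flow $J=J^0+\nabla\lfloor\psi\rfloor$ vanishes on $F$, and $\omega-J$ is the gradient of an element of $H(F,\emptyset)$. So we may use $\omega$ in place of $J$ in the definition of $Z_\sigma^\pm$. This is the point at which the absence of pins is needed.

Let $\caA$ be the intersection of $\caA_1$ with the event that $|\omega_e|D_e\le W/2$ for all $e$. Put $S=W^{-2}\sum_eD_e^3\omega_e^2$. Condition on the whole history of the sampling, and suppose that $\caA_1$ holds. The Cauchy--Schwarz inequality and Proposition \ref{p:first}(iii) give
\[
\caR(\sigma)\ge\bbE\Big(\prod_{e\notin F}\frac{\sqrt{w_e(\eta_e+\omega_e)w_e(\eta_e-\omega_e)}}{w_e(\eta_e)}\,\Big|\,\text{history}\Big)\ge\bbE\big(\one_\caA e^{-CS}\,\big|\,\text{history}\big).
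\]
Together with Proposition \ref{p:first}(i) and \eqref{e:super}, this shows that $\bbE(\Theta\caR)\ge\bbE(\Theta\one_\caA e^{-CS})$. The moment bounds for $D_e$ and $C^{\nu(e)}$ imply
\[
\bbP(\caA_1\setminus\caA)\le CW^{-4}\sum_e\bar\omega_e^4\le CW^{-4},\qquad\bbE(S\one_\caA)\le CW^{-2}\sum_e\bar\omega_e^2\le CW^{-2}\log(2+\ell).
\]
In particular $\bbE(\Theta\one_\caA)\ge\bbE\Theta-o(1)$. Jensen's inequality for the probability measure proportional to $\Theta\one_\caA\,\dd\bbP$ finishes the proof.
\end{proof}

\section{Proofs of Theorems \ref{t:lower} and \ref{t:band}}\label{s:proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t:lower}}]
The blocks of $x$ and $y$ have distance $\ell\le1+2|x-y|/W$ in $\Gamma$. The claim follows from Proposition \ref{p:reduce} and Theorem \ref{t:flow}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t:band}}]
Here $o(1)$ refers to $N\to\infty$. We have
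\begin{equation}\label{e:second}
\bbE\sum_i\lambda_i^2=N^{-4}\sum_{x,y}\bbP(x\leftrightarrow y),\qquad\lambda_1^2\le\sum_i\lambda_i^2\le\lambda_1 .
\end{equation}
In case (i), Theorem \ref{t:upper} shows that $\bbP(x\leftrightarrow y)\to0$ uniformly for $|x-y|\ge\sqrt N$. In case (ii), Theorem \ref{t:lower} bounds it below by a positive constant. This proves (i) and (ii).

In case (iii), Theorem \ref{t:lower} gives $\bbE\sum_i\lambda_i^2\ge\frac12-o(1)$. Fix $m$, and divide $\Lambda$ into rectangles $Q$ with sides between $m$ and $2m$. For a cycle $\gamma$ put $f_\gamma(Q)=|\gamma\cap Q|/|Q|$ and $f_\gamma=|\gamma|/N^2$.

The nonempty sets $\gamma\cap Q$ are the cycles of the first return map of $\pi$ to $Q$. Apply Lemma \ref{l:tilde} with this $Q$ and with $Q'=\emptyset$. The measure $\tilde\bbP$ is invariant under $\pi\mapsto\pi\circ\pi'$ for every permutation $\pi'$ of $Q$, so it makes the first return map uniform. Under $\bbP$, the law of that map is therefore within $o(1)$ of uniform in total variation. In a uniform permutation two distinct points share a cycle with probability $\frac12$. Hence $\bbE\sum_\gamma f_\gamma(Q)^2\le\frac12+m^{-2}+o(1)$, and
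\[
\sum_Q\frac{|Q|}{N^2}\,\bbE\sum_\gamma\big(f_\gamma(Q)-f_\gamma\big)^2=\sum_Q\frac{|Q|}{N^2}\,\bbE\sum_\gamma f_\gamma(Q)^2-\bbE\sum_i\lambda_i^2\le m^{-2}+o(1).
\]
So for some $Q$, the sequences $(f_\gamma)$ and $(f_\gamma(Q))$ have mean square distance at most $m^{-2}+o(1)$. Sorting does not increase this distance. The sorted sequence $(f_\gamma(Q))$ is close in law to the normalised cycle lengths of a uniform permutation of at least $m^2$ points. Letting first $N\to\infty$ and then $m\to\infty$ proves (iii).
\end{proof}

We close with a few words on what the proof does not give. The exponents in Theorems \ref{t:lower} and \ref{t:upper} have the same order but different constants. One reason is that in Section \ref{s:flow} only a fixed fraction of the arcs is resampled, while the others should contribute to the stiffness as well. For the same reason we do not identify a limit law when $W^2/\log N$ converges to a positive number. The constant $W_0$ is very large, and as we have no monotonicity in $W$, we do not show that a single critical value separates the two phases. Finally, Proposition \ref{p:first} needs many arcs between neighbouring blocks, so the method says nothing about the nearest neighbour model of \cite{BT}.

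\appendix
\section{Appendix}

We use the scales of Section \ref{s:iter}. Let $k'\le k_*$, and suppose that for each level $k<k'$ we are given centres at mutual distances greater than $R_{k+1}/3$. For an edge $e$, let $\nu(e)-1$ be the largest level $k$ that has a centre within distance $10\rho_k$ of $e$. Put $\nu(e)=0$ if there is no such level, and $\rho_{-1}=0$.

\begin{lemma}[\textbf{Flattening}]\label{l:flat}
Let $\omega$ be a real flow on $\Gamma$ whose divergence vanishes within distance $10\rho_k$ of every centre of level $k$, for all $k<k'$. Then there is a function $\psi$ such that $\omega'=\omega+\nabla\psi$ vanishes on the edges of all zones, and
\[
|\omega'_e|\le C^{\nu(e)}\max\{|\omega_f|:f\text{ within distance }10\rho_{\nu(e)-1}\text{ of }e\}.
\]
Moreover, $\psi$ vanishes at distances greater than $10\rho_{k'-1}$ from the support of $\omega$.
\end{lemma}

\begin{proof}
Extend $\omega$ by zero to all edges of $\bbZ^2$, and treat the levels in decreasing order. Let $z$ be a centre of level $k$. On $\Delta(z,3\rho_k)$ the current flow has no divergence, so it is the gradient of a function $h$ on this square. As $\rho_k<L/20$, the exterior faces in the square form a connected set. We normalise $h$ to vanish on them, or at $z$ if there are none.

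Let $\zeta$ be a cutoff that equals one on $\Delta(z,2\rho_k)$, vanishes outside $\Delta(z,3\rho_k-1)$, and is Lipschitz with constant $C/\rho_k$. Subtract $\nabla(\zeta h)$ from the flow. The new flow vanishes in $\Delta(z,2\rho_k)$ and is unchanged outside $\Delta(z,3\rho_k)$. Inside that square, it is bounded by $C$ times the maximum of the old flow there. If the old flow vanishes on the square, then $h=0$ and nothing is changed.

The squares of one level are disjoint. So level $k$ increases the flow by at most a constant factor, and it propagates dependence over a distance of at most $7\rho_k$. For large $W$ we have $\sum_{j<k}7\rho_j\le\rho_k/2$. The lower levels therefore leave the flow equal to zero on the zones of level $k$. For the same reason, level $k$ can affect the final value at $e$ only if it has a centre within distance $4\rho_k$ of $e$. Thus only the $\nu(e)$ lowest levels matter at $e$, and the bound follows. The last claim holds because $\sum_{k<k'}7\rho_k\le8\rho_{k'-1}$.
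\end{proof}

\begin{thebibliography}{99}
\bibitem{AHPS} M. Aizenman, M. Harel, R. Peled, J. Shapiro, Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models, arXiv:2110.09498.
\bibitem{Be} V. Betz, Random permutations of a regular lattice, \emph{J. Stat. Phys.} 155 (2014).
\bibitem{BT} V. Betz, L. Taggi, Scaling limit of a self-avoiding walk interacting with spatial random permutations, arXiv:1612.07234.
\bibitem{BU} V. Betz, D. Ueltschi, Spatial random permutations and infinite cycles, \emph{Comm. Math. Phys.} 285 (2009).
\bibitem{DH} R. Drogin, F. Hern\'andez, Exponential localization of spatial random permutations in one dimension, arXiv:2603.01242.
\bibitem{DRS} B. Durand, A. Romashchenko, A. Shen, Fixed-point tile sets and their applications, \emph{J. Comput. System Sci.} 78 (2012).
\bibitem{EP} D. Elboim, R. Peled, Limit distributions for Euclidean random permutations, \emph{Comm. Math. Phys.} 369 (2019).
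\bibitem{vEL} D. van Engelenburg, M. Lis, An elementary proof of phase transition in the planar XY model, \emph{Comm. Math. Phys.} 399 (2023).
\bibitem{Fe} R. P. Feynman, Atomic theory of the $\lambda$ transition in helium, \emph{Phys. Rev.} 91 (1953).
\bibitem{FS} J. Fr\"ohlich, T. Spencer, The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, \emph{Comm. Math. Phys.} 81 (1981).
\bibitem{FM} Y. V. Fyodorov, S. Muirhead, The band structure of a model of spatial random permutation, \emph{Probab. Theory Related Fields} 179 (2021); arXiv:1807.05910.
\bibitem{GP} A. Gladkich, R. Peled, On the cycle structure of Mallows permutations, \emph{Ann. Probab.} 46 (2018).
\bibitem{KTW} A. Klippel, L. Taggi, W. Wu, Dimer model and random lattice permutations with general weights, arXiv:2609.29671.
\bibitem{LY} X. Lai, F. Yang, Localization lengths for two-dimensional random band matrices: exponential lower bounds, arXiv:2609.24426.
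\bibitem{La} P. Lammers, Height function delocalisation on cubic planar graphs, \emph{Probab. Theory Related Fields} 182 (2022).
\bibitem{MN} M. Marcus, M. Newman, Inequalities for the permanent function, \emph{Ann. of Math.} 75 (1962).
\bibitem{MS} O. McBryan, T. Spencer, On the decay of correlations in $SO(n)$-symmetric ferromagnets, \emph{Comm. Math. Phys.} 53 (1977).
\bibitem{MP} P. Mi\l o\'s, R. Peled, Delocalization of two-dimensional random surfaces with hard-core constraints, \emph{Comm. Math. Phys.} 340 (2015).
\bibitem{Pf} C.-E. Pfister, On the symmetry of the Gibbs states in two dimensional lattice systems, \emph{Comm. Math. Phys.} 79 (1981).
\bibitem{QT} A. Quitmann, L. Taggi, Macroscopic loops in the Bose gas, spin $O(N)$ and related models, \emph{Comm. Math. Phys.} 400 (2023).
\bibitem{Ta} L. Taggi, Uniformly positive correlations in the dimer model and macroscopic interacting self-avoiding walk in $\bbZ^d$, $d\ge3$, \emph{Comm. Pure Appl. Math.} 75 (2022).
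\bibitem{TW} L. Taggi, W. Wu, Mermin--Wagner theorem for dimers, monomer double-dimers, and spatial random permutations, preprint (2023).
\end{thebibliography}

\end{document}
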